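\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{definition}
\newtheorem{setting}[thm]{Setting}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\def\epsilon{\varepsilon}
\def\phi{\varphi}
\newcommand{\sO}{\mathcal O}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\K}{\mathbb K}
\newcommand{\m}{\mathfrak m}
\newcommand{\ba}{\mathfrak a}
\newcommand{\bb}{\mathfrak b}
\newcommand{\tv}{\widetilde v}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Div}{div}
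\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dlog}{dlog}

\title[Weak Fano fourfolds in positive characteristic]{Volumes and birational boundedness of weak Fano fourfolds in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the weak and the birational form of the BAB conjecture for weak Fano varieties of dimension at most four in every positive characteristic: the $\epsilon$-lc ones have bounded anti-canonical volume and are birationally bounded. Nothing is assumed about the Gorenstein index, complements or cohomology, and the proof uses neither the minimal model program nor resolution of fourfolds. Along the way, we prove a version of Birkar's lower bound for log canonical thresholds on regular threefolds over imperfect fields.
\end{abstract}

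\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A normal projective variety $X$ is \emph{$\epsilon$-lc weak Fano} if $-K_X$ is a nef and big $\Q$-Cartier divisor and every prime divisor over $X$ has log discrepancy at least $\epsilon$. Alexeev \cite{Ale} showed that such surfaces are bounded in every characteristic. The same is expected in all dimensions.

\begin{conj}[BAB conjecture, without boundary]\label{BAB}
For a fixed algebraically closed field $k$, dimension $n$ and number $\epsilon>0$, the $\epsilon$-lc weak Fano $n$-folds over $k$ are bounded.
\end{conj}

Two of its consequences have been studied in their own right. The \emph{weak} BAB conjecture asks for an upper bound for $(-K_X)^n$, and the \emph{birational} BAB conjecture asks for boundedness up to birational equivalence.

In characteristic $0$, Conjecture \ref{BAB} is a theorem of Birkar \cite{Bir1,Bir2}. For singular threefolds in characteristic $p>5$, Das \cite{Das} bounded the volume in the presence of a suitable complement, and Zhuang \cite{Zhu} did so when the Seshadri constant is large. Sato \cite{Sat} proved boundedness under assumptions on the Gorenstein index, a complement and cohomology. The threefold case in sufficiently large characteristic was recently obtained by Liu and by Jiang (see \cite{Jia} and the references there). These works depend on resolution of singularities and the minimal model program for threefolds. As far as we know, the literature contains no bound for the volume of $\epsilon$-lc Fano fourfolds in positive characteristic. Our main result gives one for every $p$.

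\begin{thmA}[Theorem \ref{final}]\label{A}
Fix an algebraically closed field $k$ of characteristic $p>0$ and a number $\epsilon>0$. Let $\mathcal D$ be the set of $\epsilon$-lc weak Fano varieties over $k$ of dimension at most four.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item There is a number $V$ such that $(-K_X)^{\dim X}\le V$ for all $X\in\mathcal D$.
\item $\mathcal D$ is birationally bounded.
\end{enumerate}
\end{thmA}

For threefolds the proof gives more, also when $p=2,3,5$.

\begin{thmA}[Theorem \ref{final}]\label{B}
There are an integer $m>0$ and a number $\alpha>0$ such that, for every $X\in\mathcal D$ of dimension at most three, $|-mK_X|$ is birational and $(X,\alpha B)$ is lc for all $0\le B\sim_\Q-K_X$.
\end{thmA}

\begin{rem}
We do not prove Conjecture \ref{BAB} itself, and our constants are not effective. The bound on the dimension is used only for the generic fiber of a fibration, where we need resolution of singularities and Theorem \ref{E} below.
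\end{rem}

In characteristic $0$, a large volume is exploited by creating and cutting non-klt centers. This relies on vanishing theorems. We use instead the following structure theorem, which holds in all dimensions and for arbitrary singularities.

\begin{thmA}[Theorem \ref{fibration}]\label{C}
Let $X_i$ be a sequence of normal projective $n$-folds over $k$ such that $L_i=-K_{X_i}$ is nef and big. Let $m_i$ be the least positive integer such that $|m_iL_i|$ is generically finite and separable. After passing to a subsequence, there are a constant $C$, dominant rational maps $X_i\dashrightarrow Z_i$, ample Cartier divisors $M_i$ on $Z_i$ and effective divisors $G_i\sim j_iL_i$ with $j_i\le Cm_i$ such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $H^0(Z_i,aM_i)\subseteq H^0(X_i,aG_i)$ for all $a\ge0$;
\item the volume of $m_iL_i$ on the generic fiber is at most $C$;
\item either $Z_i$ is a point, or the Seshadri constant $\lambda(M_i)$ at the geometric generic point tends to infinity.
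\end{enumerate}
\end{thmA}

That a gap in local positivity produces a fibration is an idea of Ein--K\"uchle--Lazarsfeld \cite{EKL} and Nakamaye \cite{Nak}; see also \cite{AI}. Their differentiation argument needs characteristic $0$. We replace it by a finite-dimensional space of functions which is stable under Cartier operators, as in Christol's theorem \cite{Chr}.

The next result shows that the base cannot be very positive unless $G$ is very singular on the generic fiber. Its proof is an iteration of the Cartier operator, in the spirit of \cite{PS} and \cite{MS}.

\begin{thmA}[Theorem \ref{base}]\label{D}
Let $X\dashrightarrow Z$, $M$ and $G\sim-jK_X$ be as in Theorem \ref{C}\textup{(i)}, with $d=\dim Z\ge\max\{1,n-3\}$. If $0<\theta<1/j$ is rational and $(X,\theta G)$ has positive log discrepancy at every divisor dominating $Z$, then $\theta\lambda(M)\le n+d+1$.
\end{thmA}

It remains to bound $\theta$ from below. The generic fiber lives over an imperfect field and need not be geometrically reduced. We prove the following analogue of \cite[Theorem 1.8]{Bir2}, where $A_Y$ denotes the log discrepancy.

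\begin{thmA}[Theorem \ref{lct}]\label{E}
Given $p$, $N$ and $\epsilon>0$, there is $\alpha>0$ with the following property. Let $\K$ be a field of characteristic $p$ with $[\K:\K^p]\le p^N$. Let $Y\subseteq\PP^N_\K$ be a regular closed subvariety of dimension at most three and $D$ an effective Weil divisor on $Y$, both of degree at most $N$. Let $\ba\neq0$ be an ideal and $\ell>0$ an integer such that $\ba(N\ell)$ is globally generated. If
\[
a(E):=A_Y(E)+\ord_ED-\tfrac1\ell\ord_E\ba\ge\epsilon
\]
for all prime divisors $E$ over $Y$, then $a(E)\ge\alpha A_Y(E)$ for all $E$.
\end{thmA}

Birkar's proof lifts complements, which we cannot do. We pass to a limit valuation and show that it is quasi-monomial (Theorem \ref{qm}). This is a three-dimensional statement of the kind conjectured by Jonsson and Musta\c t\u a \cite{JM}, whose reduction to affine space we follow. For characteristic $0$, see \cite{Xu,ZV}. Because of wild ramification, our proof is a direct study of a two-parameter family of discs in the Berkovich affine plane.

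\section{Preliminaries}

\subsection{Notation and conventions}\label{notation}
\begin{enumerate}
\item The field $k$ is algebraically closed of characteristic $p>0$, $q=p^e$, and $0<\epsilon\le1$. All ground fields are $F$-finite. A \emph{variety} is integral, but not necessarily geometrically integral. We regard $H^0(X,D)$ as a space of rational functions.
\item Valuations are trivial on the ground field, and are real unless stated otherwise. We write $\Gamma_v$ for the value group, $\gr_vK$ for the associated graded ring and $\ini(f)$ for the initial form of $f$. The valuation is \emph{Abhyankar} if its rational rank and the transcendence degree of its residue field add up to the transcendence degree of $K$.
\item In dimension at most three, projective log resolutions exist (\cite{CP}, \cite[Proposition 2.14]{BMP}). Hence real Abhyankar valuations are \emph{quasi-monomial}, that is, monomial on some SNC model. The \emph{retraction} $\tv$ of $v$ to an SNC model is the monomial valuation which agrees with $v$ on the boundary components. We have $\tv\le v$ on the local ring at the center of $v$. For each $f$, we have $\tv(f)=v(f)$ on all sufficiently high models (cf.~\cite[Sections 3, 4]{JM}).
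\item Let $M$ be an ample Cartier divisor on a projective $d$-fold $Z$ over $k$, and let $\lambda(M)$ be its Seshadri constant at the geometric generic point. If $0<\lambda'<\lambda(M)$, then at a general closed point $H^0(aM)$ separates $\lfloor\lambda'a\rfloor$-jets for all $a\gg0$ (cf.~\cite[Section 2.4]{Sat}). In particular, $H^0(aM)$ spans $k(Z)$ over $k(Z)^q$ if $q\gg0$ and $a\ge dq/\lambda'$.
\end{enumerate}

\subsection{The Cartier operator and log discrepancies}

Let $K$ be a function field with $[K:K^p]=p^n$. A \emph{form} is an element of $\bigwedge^n\Omega_{K/\mathbb F_p}$. For a $p$-basis $z=(z_1,\dots,z_n)$, put $\dlog z=\bigwedge dz_i/z_i$. The Cartier operator
\[
T^e\Big(\sum_{0\le a_i<q}f_a^q\,z^a\dlog z\Big)=f_0\dlog z
\]
does not depend on $z$. On a normal model $X$, the divisor of a non-zero form is a canonical divisor. For a Weil divisor $D$, the operator $T^e$ maps forms with poles at most $qD$ to forms with poles at most $D$.

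A $p$-basis $z$ is \emph{adapted} to a valuation $v$ if $v(\sum f_a^qz^a)=\min v(f_a^qz^a)$ always holds for $q=p$, and hence for all $q$. An Abhyankar valuation of any rank has an adapted $p$-basis: lift a basis of $\Gamma_v$ and a $p$-basis of the residue field. For a form $\xi$ we then set $A_\xi(v)=v(\xi/\dlog z)$. The following is well known (cf.~\cite{Can}).

\begin{lem}\label{cartier}
Let $z$ be adapted to $v$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $A_{T^e\xi}(v)\ge A_\xi(v)/q$. Equality holds if and only if the coefficient of $z^0$ in $\ini(\xi/\dlog z)$, expanded over $(\gr_vK)^q$, is non-zero.
\item For every $p$-basis $y$ we have $A_{\dlog y}(v)\ge0$, with equality if and only if $y$ is adapted to $v$. In particular $A_\xi(v)$ does not depend on $z$.
\end{enumerate}
\end{lem}

\begin{proof}
The first assertion is clear. Since $T^e$ fixes $\dlog y$, it gives the inequality in (2). If equality holds, then (1) applied to $fy^{-a}\dlog y$ shows that $y$ is adapted. The converse follows by exchanging $y$ and $z$.
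\end{proof}

If $K_X$ is $\Q$-Cartier, the log discrepancy is $A_X(v)=A_\xi(v)-v(\Div_X\xi)$. It is linear on each cone of monomial valuations, and by (2) it does not increase under retraction. Suppose that $v$ is centered at the maximal ideal $\m$ of a regular local ring $R$ of $X$, and that $\xi$ generates $\omega_R$. Then (1) gives
\begin{equation}\label{Aformula}
(p-1)A_X(v)=\max_{0\ne f\in R}\big\{v(f)-p\,v(T^1(f\xi)/\xi)\big\}.
\end{equation}
It also gives the first of the following inequalities for test ideals:
\begin{equation}\label{test}
c\,v(\ba)-A_X(v)\le v(\tau(\ba^c))\le c\,v(\ba).
\end{equation}
The second holds because $\ba^{\lceil cq\rceil}\subseteq\tau(\ba^c)^{[q]}$ (see \cite{BMS}). Since $\tau(f^c)=R$ for $c<1/\ord_\m f$, we obtain Izumi's inequality $v(f)\le A_X(v)\ord_\m f$.

\subsection{Bounded sequences}\label{ultra}

We fix a non-principal ultrafilter on $\mathbb N$. Limits are taken along it, and statements about a sequence are meant for almost all indices. We usually omit the index. The letter $C$ denotes constants which do not depend on it.

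Let $\K_i$ be fields with $[\K_i:\K_i^p]=p^d$. Their ultraproduct $\K^*$ satisfies the same equality. A sequence of subschemes, ideals, functions or morphisms is \emph{bounded} if it is given by polynomials of bounded degree in a fixed number of variables. Such a sequence is the same as one object over $\K^*$. By \cite{vdDS}, this correspondence respects inclusions of ideals, radicals, irreducible components, dimensions and degrees. Reduced equidimensional subschemes of bounded degree in a fixed $\PP^N$ are bounded. The correspondence also respects regularity, by the Jacobian criterion for absolute differentials.

Thus a log resolution over $\K^*$ gives a bounded sequence of log resolutions. A monomial valuation $u$ on it gives monomial valuations $u_i$ with the same weights, and $u$ and $u_i$ take the same values on corresponding functions and ideals.

\section{Fibrations with bounded fibers}

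In this section, we prove Theorem \ref{C}.

\subsection{An affine chart}

\begin{setting}\label{set}
Let $X$ be a normal projective $n$-fold over $k$ with function field $K$, such that $-K_X$ is a nef and big $\Q$-Cartier divisor. Let $m$ be the least positive integer for which there are $D_0\in|-mK_X|$ and a $p$-basis $y_1,\dots,y_n\in H^0(X,D_0)$ of $K$. We put
\[
\omega=dy_1\wedge\dots\wedge dy_n,\qquad K_X=\Div\omega,\qquad L=-K_X,\qquad H=mL.
\]
The divisor $D_1=K_X+(n+1)D_0$ is effective. Let $W=H^0(X,D_0+2D_1)$, and let $X^\circ$ be the spectrum of the ring of regular functions on $X\setminus\Supp(D_0+D_1)$. For $f\in K$, we write
\[
f=\sum_{0\le a_i<q}\psi^e_a(f)^q\,y^a,\qquad\text{so that}\quad\psi_a^e(f)=T^e(fy^{q-1-a}\omega)/\omega .
\]
\end{setting}

\begin{lem}\label{chart}
\begin{enumerate}[label=\textup{(\arabic*)}]
\item We have $\psi_a^e(W)\subseteq W$, $X^\circ=\Spec k[W]$ and $H^n\le n!\dim W$.
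\item Let $\mathcal S\subseteq\Spec\operatorname{Sym}W$ be defined by $[1]=1$ and the equations $[f]=\sum_a[\psi^1_a(f)]^p[y]^a$ for $f\in W$. Then $X^\circ$ is open and closed in $\mathcal S$, and $y\colon X^\circ\to\mathbb A^n$ is \'etale.
\item If a prime divisor $E$ over $X$ has a center on $X^\circ$, then $\ord_EL=0$.
\end{enumerate}
\end{lem}

\begin{proof}
If $f\in H^0(q(D_0+D_1))$, then $fy^{q-1-a}\omega$ has poles at most $q((n+2)D_0+D_1)$. Hence $\psi_a^e(f)\in W$. This applies to all $f\in W$, and to any regular function on $X^\circ$ when $q\gg0$. It also gives $h^0(qD_0)\le q^n\dim W$. This proves (1).

The module $\Omega_{\mathcal S}$ is generated by $dy_1,\dots,dy_n$, and $X^\circ$ is a closed subvariety of $\mathcal S$ of dimension $n$. This proves (2).

For (3), let $D$ be $D_0$ or $D_1$. The elements of $H^0(\ell D)$ are regular on $X^\circ$, so every member of $|\ell D|$ has order at least $\ell\ord_ED$ along $E$. As $D$ is nef and big, $\ord_ED=0$. Finally, $L=(n+1)D_0-D_1$.
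\end{proof}

\subsection{Construction of the fibration}

\begin{thm}[Theorem \ref{C}]\label{fibration}
Consider a sequence of varieties as in Setting \ref{set}, with $n$ fixed. There are normal projective varieties $Z$, of fixed dimension $d=n-r$, whose function fields $\K$ are subfields of $K$ algebraically closed in $K$. There are also effective ample Cartier divisors $M$ on $Z$ and effective divisors $G\sim jL$ with $0<j\le Cm$, such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $H^0(Z,aM)\subseteq H^0(X,aG)$ for all $a\ge0$;
\item $(H^r)_\K\le C$, where $(-)_\K$ is computed on the generic fiber of a model of $X$ mapping to both $X$ and $Z$;
\item either $d=0$ or $\lambda(M)\to\infty$;
\item the projective closures $\overline F$ of $\Spec\K[W]$, embedded by $\K W$, form a bounded sequence.
\end{enumerate}
\end{thm}

\begin{proof}
\textbf{Step 1}: We construct the fibers. Let $\Omega\supseteq K$ be an algebraically closed field of infinite transcendence degree over $k$. For $x\in X^\circ(\Omega)$, put
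\[
W_x^q=(W\otimes\Omega)\cap\m_x^{[q]}=\{f\in W\otimes\Omega\mid\psi_a^e(f)(x)=0\text{ for all }a\}.
\]
Let $V_x^q\subseteq X^\circ_\Omega$ be its zero set. Since $\psi_a^{e'}(W_x^{qq'})\subseteq W_x^q$ for $q'=p^{e'}$, we have
\begin{equation}\label{trans}
x'\in V_x^q\ \Longrightarrow\ V_{x'}^{q'}\subseteq V_x^{qq'} .
\end{equation}
From now on, $x$ is the generic point given by $K\subseteq\Omega$. For each $q$, the number $\dim_xV_x^q$ is constant for almost all indices. This constant is non-decreasing in $q$, so it has a fixed value $r$ for all $q\ge q_0=p^{e_0}$.

Let $V$ be an $r$-dimensional component of $V_x^{q_0}$ through $x$. It is also a component of $V_x^{q_0^2}$. Let $x'$ be a generic point of $V$ over $\overline K$. Then $x'$ is conjugate to $x$ over $k$, so \eqref{trans} shows that $V$ is the only component of $V_{x'}^{q_0}$ through $x'$. By conjugation, $V$ is the only component of $V_x^{q_0}$ through $x$, and $x$ is a generic point of $V$ over its field of definition $\mathbb L\supseteq k$.

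\textbf{Step 2}: We construct the base. Let $K^b$ be the set of sequences of rational functions whose poles are bounded by a member of $|jL|$ with $j=O(m)$. It is a subfield of the ultraproduct of the fields $K$, and it contains every sequence from $W$.

The space $W_x^{q_0}$ is the kernel of the linear map $f\mapsto(\psi_a^{e_0}(f)(x)^{q_0})_a$. This map has rank at most $q_0^n$, and its matrix has entries in $K^b$. So the zero set of $W_x^{q_0}$ in $\mathcal S$ lies in an affine space of fixed dimension with coordinates from $W$. There it is defined by equations of bounded degree with coefficients in $K^b$. By Lemma \ref{chart}(2), $V$ is its only component through the $K^b$-point $x$. Hence $V$ is defined over $(K^b)^{1/q_1}$ for a fixed power $q_1$ of $p$.

Put $\K=K\cap\overline{\mathbb L}$. Then $\mathbb L\subseteq\K^{1/q_1}$, and $K\K^{1/q_1}$ is the function field of $V$ over $\K^{1/q_1}$. In particular it is separable over $\K^{1/q_1}$, and $K/\K$ has transcendence degree $r$.

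Choose $w_1,\dots,w_s\in W$ which form a basis of the image of $W\otimes\Omega$ in $\sO(V)$. Here $s\le q_0^n$. For $f\in W$, write $f|_V=\sum_lu_l(f)^{1/q_1}w_l|_V$. Then $u_l(f)\in\K$, and
\begin{equation}\label{coeff}
f^{q_1}=\sum_lu_l(f)\,w_l^{q_1},\qquad u_l(f)=\sum_ac_{la}\,\psi_a^{e_0}(f)^{q_0q_1},
\end{equation}
with $c_{la}\in K^b$ independent of $f$. Let $U\subseteq\K$ be the $k$-span of $1$ and all $u_l(f)$. By \eqref{coeff}, $\dim W\le s\dim U$, and $U\subseteq H^0(X,G)$ for some effective $G\sim jL$ with $0<j\le Cm$.

The $u_l(f)$ determine the linear span of $V$, and $V$ is a component of the intersection of this span with $X^\circ_\Omega$. Thus $\K$ is finite over $k(U)$. Let $Z$ be the normalization in $\K$ of the projective variety defined by $U$, and let $M$ be the pullback of the hyperplane at infinity. Then (i) holds by integral dependence.

\textbf{Step 3}: We prove (ii) and (iv). On a common model, $G-M$ is effective. By Lemma \ref{chart}(1),
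\[
(H^r)_\K\cdot(M^d)=H^rM^d\le CH^n\le C'\dim U\le C'((M^d)+d),
\]
which gives (ii). As $(2n+3)H-(D_0+2D_1)$ is big, the degree of $\overline F$ is bounded too.

The scheme $\overline F_\Omega$ has no embedded points, and it is a multiple structure of bounded multiplicity on the closure of $V$. Every element of $W_x^{q_0q'}$ lies in the $q'$-th Frobenius power of the ideal of $V$. So it vanishes on $\overline F_\Omega$ for a fixed large $q'$. Hence $\dim_\K\K W\le(q_0q')^n$, which gives (iv).

\textbf{Step 4}: We prove (iii). Suppose that $d>0$ and $\lambda(M)<q$ for a fixed $q\ge q_0$. Let $z\in Z(\Omega)$ be the image of $x$. There is a curve $\Gamma\subseteq Z_\Omega$ with $M\cdot\Gamma<q\operatorname{mult}_z\Gamma$.

The formulas \eqref{coeff} extend semilinearly to $W\otimes\Omega$. For $f\in W_x^q$, the second one shows that $u_l(f)\in U\otimes\Omega$ has order at least $qq_1$ at $x$. Since $K\K^{1/q_1}/\K^{1/q_1}$ is separable, it has order at least $qq_1$ on the $q_1$-th Frobenius cover of $Z$. Its order at $z$ is therefore at least $q$, so it vanishes on $\Gamma$. By the first formula, $f$ vanishes near $x$ on the preimage of $\Gamma$. Thus $\dim_xV_x^q\ge r+1$, a contradiction.
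\end{proof}

\section{Positivity of the base and singularities of the generic fiber}

In this section, we prove Theorem \ref{D} and a bound for denominators. We fix one variety $X$ as in Setting \ref{set}, and $Z$, $M$, $G\sim jL$ satisfying Theorem \ref{fibration}(i), with $d=\dim Z\ge1$ and $\K=k(Z)$. Let $F$ be the normalization of the closure of $\Spec K$ in $X\times\Spec\K$. A prime divisor over $X$ is \emph{horizontal} if its valuation is trivial on $\K$. These are exactly the prime divisors over $F$.

\begin{thm}[Theorem \ref{D}]\label{base}
Assume that $\dim F\le3$. Let $0<\theta<1/j$ be a rational number such that $A_X(E)>\theta\ord_EG$ for every horizontal $E$. Then $\theta\lambda(M)\le n+d+1$.
\end{thm}

\begin{proof}
\textbf{Step 1}: Choose an effective Cartier divisor $E_0$ whose support contains those of $L$ and $G$, such that $L-\eta E_0$ is ample for small $\eta>0$. For small rational $\eta>0$, put $\Delta=\theta G+\eta E_0$. Then $N=L-\Delta$ is ample.

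Let $Y$ be a log resolution of $F$, with morphism $\pi\colon Y\to X$, on which $K_Y=\Div_Y\omega$ and $\pi^*E_0$ are supported on an SNC divisor $\Sigma$. Write $K_Y+B=-\pi^*N$. If $\eta$ is small, all coefficients of $B$ are less than one. Choose $e_0$ such that
\[
\Theta=\Big(1-\frac1{p^{e_0}-1}\Big)\Sigma
\]
exceeds $B$ along every component of $\Sigma$.

Fix $\ell_0$ such that $\ell_0N$ is very ample. Let $e$ be a large multiple of $e_0$, and let $\ell$ be the largest multiple of $\ell_0$ below $q$. Comparing the terms which grow with $q$, we get
\begin{equation}\label{round}
\lfloor\theta q\rfloor G+\ell N\le(q-1)L,\qquad(1-q)(K_Y+\Theta)\le\ell\pi^*N .
\end{equation}
Put $t^e(g)=T^e(g\omega)/\omega$. Let $P$ be a sufficiently ample divisor on $Y$, independent of $e$, and let $V=H^0(Y,P)$. We claim that
\begin{equation}\label{fixed}
t^e\big(V^q\cdot H^0(X,\ell N)\big)\supseteq V ,
\end{equation}
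where products denote spans of products. Indeed, $V^q=H^0(qP)$. By Fujita vanishing and the Koszul complex of the free system $\pi^*|\ell_0N|$, the space in parentheses is $H^0(Y,qP+\ell\pi^*N)$. It contains $H^0(qP+(1-q)(K_Y+\Theta))$. Since $\Sigma$ is SNC, the map
\[
F^{e_0}_*\sO_Y((1-p^{e_0})(K_Y+\Theta))\to\sO_Y
\]
is surjective. Fujita vanishing for its kernel shows that each of the $e/e_0$ maps composing $H^0(qP+(1-q)(K_Y+\Theta))\to H^0(P)$ is surjective. This proves \eqref{fixed}.

\textbf{Step 2}: Suppose that $\theta\lambda'>n+d+1$ for some $\lambda'<\lambda(M)$. Choose a divisor $G_0$ on $X$ with $\K\cdot H^0(X,G_0)\supseteq V$, and a general closed point $x\in X$ with image $z\in Z$. Put
\[
W_s=\{f\in H^0(X,G_0)\mid\ord_xf\ge s\}.
\]
We show that $\K W_s\supseteq V$ implies $\K W_{s+1}\supseteq V$. This is absurd, because $W_s=0$ for $s\gg0$.

Choose $0\neq u_0\in H^0(\lceil(n+1)q/\lambda'\rceil M)$ of order at least $(n+1)q$ at $z$. Consider the products
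\[
g=f_1\cdots f_q\,u_0\,u\,h,\qquad f_i\in W_s,\quad u\in H^0(\lceil dq/\lambda'\rceil M),\quad h\in H^0(X,\ell N).
\]
By \eqref{round}, $g\in H^0(qG_0+(q-1)L)$, so $t^e(g)\in H^0(G_0)$. Moreover $g\in\m_x^{q(s+n+1)}\subseteq(\m_x^{s+1})^{[q]}$, so $t^e(g)\in W_{s+1}$. The elements $u_0u$ span $\K$ over $\K^q$. Hence the $\K$-span of the $t^e(g)$ contains the left-hand side of \eqref{fixed}, and so contains $V$.
\end{proof}

\begin{prop}\label{index}
Let $E$ be a prime divisor on $F$, and let $\iota$ be the denominator of $\ord_EL$. Then
\[
A_X(E)\le\frac1\iota+\frac d{\lambda(M)}\ord_EG .
\]
\end{prop}

\begin{proof}
Take $\theta>d/\lambda(M)$, and let $\gamma$ be the least element of $\frac1\iota\Z$ larger than $\theta\ord_EG$. It suffices to show that $A_X(E)\le\gamma$. Write $\gamma=b+l\ord_EL$ with $b,l\in\Z$.

Let $R$ be the local ring of $X$ at the center of $E$, with residue field $\kappa$. By the definition of $F$, the residue field $\kappa(E)$ is finite over $\kappa\K$. Choose $h_0,\dots,h_s\in R$ of equal order along $E$ such that the residues of the $h_i/h_0$ span $\kappa(E)$ over $\kappa\K$.

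Put $a=\lfloor\theta q\rfloor$. For $q\gg0$ there is a form $\xi_0$ with poles at most $qlL-aG$ on $\Spec R$ such that $A_{h_0\xi_0}(E)=qb$. Indeed, this asks the effective divisor $\Div\xi_0+qlL-aG$ to have order $q\gamma-a\ord_EG+O(1)$ along $E$, and this number tends to infinity. Only finitely many divisor classes of $R$ occur, and $\ord_E(R\setminus0)$ contains all large integers.

The forms $\xi=u\,c\,h_i\xi_0$, with $u\in H^0(aM)$ and $c\in R^\times$, have poles at most $qlL$ on $\Spec R$. The residues of the $uch_i/h_0$ span $\kappa(E)$ over $\kappa(E)^q$. By Lemma \ref{cartier}(1), one of these forms satisfies $A_{T^e\xi}(E)=b$. Since $T^e\xi$ has poles at most $lL$, we get $b-A_X(E)+l\ord_EL\ge0$.
\end{proof}

\section{Log canonical thresholds in dimension three}

In this section, we prove Theorem \ref{E}. The notation is independent of the two previous sections, and $\kappa$ is an $F$-finite field.

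\subsection{Valuations attached to discs}

Let $K_1$ be a function field over $\kappa$ with an Abhyankar valuation $w$ of any rank. We extend $w$ to $\overline{K_1}$. The disc $\{w(x-\alpha)\ge\rho\}$, with center $\alpha\in\overline{K_1}$ and \emph{level} $\rho$, defines the Abhyankar valuation
\[
v^\rho(f)=\min_l\{w(\partial_lf(\alpha))+l\rho\}
\]
on $K_1[x]$, where $\partial_l$ is the $l$-th Hasse derivative in $x$.

The level is \emph{generic} if $\rho\notin\Gamma_w\otimes\Q$. In that case the minimum is attained at a single index $N(f)$, which is the number of roots of $f$ in the disc. Roots are always counted with multiplicity. We extend $N$ to rational functions and write $N_0>0$ for the generator of its image. Let $G^0\subseteq\gr K_1(x)$ be the part where $N=0$, and put $\mu=[G^0:\gr K_1]$.

\begin{lem}\label{disc}
\begin{enumerate}[label=\textup{(\arabic*)}]
\item Let the level be generic, and let $\alpha$ be a point of the disc of least degree over the henselization $K_1^h$. Then this degree is $\mu$, we have $G^0\cong\gr K_1^h(\alpha)$, and $\mu/N_0$ is the number of conjugates of the disc over $K_1^h$.
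\item If $w$ is real and $\omega=\xi\wedge dx$ for a non-zero form $\xi$ of $K_1$, then
\[
A_\omega(v^{\rho'})-A_\omega(v^\rho)\ge\int_\rho^{\rho'}N_0\qquad(\rho<\rho').
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) Henselization does not change the graded rings. Let $P$ be the minimal polynomial of $\alpha$. Polynomials of smaller degree have no root in the disc. So $P$-adic expansions show that $N_0=N(P)$ and $G^0\cong\gr K_1^h(\alpha)$. The field $K_1$ is defectless by \cite[Theorem 1.1]{Kuh}, hence $\mu=\deg P$. The roots of $P$ are equally distributed among the conjugate discs.

(2) Let $v'$ be the Gauss extension of $v^{\rho'}$ to $K_1(x,\eta)$ with $v'(\eta)=\rho$. It restricts to $v^\rho$ on $K_1(x+\eta)$. Let $z$ be a $p$-basis adapted to this restriction. Evaluating $A_{\omega\wedge d\eta/\eta}(v')$ in two ways, we get
\[
A_\omega(v^{\rho'})=A_\omega(v^\rho)+A_{\dlog(z,\eta)}(v').
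\]
If the last term were zero, Lemma \ref{cartier}(2) would make $v'$ the Gauss extension of its restriction to $K_1(x+\eta)$. It would then restrict to $v^\rho$ on $K_1(x)$, which is false. Thus $A_\omega(v^\rho)$ is strictly increasing in $\rho$.

Now let $\rho$ be generic, let $z$ be adapted to $v^\rho$, and put $h=\omega/\dlog z$. For all $\rho'$ near $\rho$,
\[
A_\omega(v^{\rho'})\ge v^{\rho'}(h)=A_\omega(v^\rho)+N(h)(\rho'-\rho).
\]
Taking $\rho'<\rho$ gives $N(h)>0$. So the derivative is at least $N_0$ almost everywhere.
\end{proof}

\subsection{Okounkov bodies}

\begin{lem}\label{okounkov}
Let $K_0$ be a function field over $\kappa$, and let $v$ be an Abhyankar valuation of any rank on $K_0(x_1,\dots,x_s)$ such that $\Gamma_v/v(K_0^\times)$ has rank $s$. Let $\nu\colon\Gamma_v\to\R^s$ be the induced map, and let $\Delta$ be the closure of
\[
\{\nu(v(f))/m\mid0\neq f\in K_0[x_1,\dots,x_s],\ \deg f\le m\}.
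\]
Put $\omega=\xi\wedge dx_1\wedge\dots\wedge dx_s$ for a non-zero form $\xi$ of $K_0$. If $\gamma\in\Gamma_v$ and $\nu(\gamma)$ is interior to $m\Delta$, then there is a polynomial $h$ of degree at most $m$ with $v(h)=\gamma-A_\omega(v)$.
\end{lem}

\begin{proof}
The part $G'$ of the graded ring where $\nu=0$ is finite over $\gr K_0$. So there are $m_0$ and a polynomial $h_0\ne0$ such that every homogeneous element of $\ini(h_0)G'$ is the initial form of a polynomial of degree at most $m_0$.

Choose $f$ with $v(f)=\gamma$, and an adapted $p$-basis $z$. By \cite[Theorem 1.6]{KK}, for $q\gg0$ the point $\nu(q\gamma-A_\omega(v)-v(h_0))$ is attained by a polynomial of degree at most $qm-m_0$. Hence $\ini(f^q\dlog z/\omega)=\ini(g)$ for some $g$ of degree at most $qm$. Take $h=T^e(g\omega)/\omega$ and apply Lemma \ref{cartier}(1).
\end{proof}

Now let $K_0=\kappa(t)$ with the $t$-adic valuation, and let $w$ be an extension to $K_1=K_0(y)$ of rational rank two, not necessarily real. Let $P\in K_0[y]$ be monic of least degree $b$ with $w(P)\notin\Q$. Then $\Gamma_w\subseteq\Q+\Z w(P)$ and $[\gr K_1:\gr K_0(P)]=b$, as in Lemma \ref{disc}(1).

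Let $v$ be attached to a disc of generic level $\rho$ over $w$. Define $a(f)\in\Q$ by
\[
v(f)\equiv a(f)\,w(P)+N(f)\,\rho\pmod\Q .
\]
Define $a_\omega$ and $N_\omega$ in the same way from $A_\omega(v)$, where $\omega=\xi\wedge dy\wedge dx$. The image of $a$ is $\frac1\iota\Z$ for some $\iota\le\mu$. Let $\beta$ be the degree over $\gr K_0$ of the part of $G^0$ where $a=0$. Then $\iota\beta=\mu b$, so
\begin{equation}\label{stein}
b\le\beta\le\mu b .
\end{equation}

\begin{lem}\label{thin}
Suppose that $N(g)\ge c\deg g>0$ for some $g\in K_0[x,y]$. Put $\delta=3N_0/(c^2b)$. Then:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $|a(f)|\le\deg f/(cb)$ for all non-zero $f\in K_0[x,y]$;
\item $N_\omega\le N_0$, $\mu\le N_0/c$ and $-\delta\le a_\omega\le1/\iota+\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The values of $(a,N)$ on $f_1=\partial_{N(f)}f$ and $f_2=g/\partial_{N(g)}g$ are $(a(f),0)$ and $(0,N(g))$. If $a(f)\neq0$, then B\'ezout's theorem and the fundamental inequality give
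\[
\deg f\deg g\ge[K_0(x,y):K_0(f_1,f_2)]\ge\frac{N(g)}{N_0}\,|a(f)|\,\mu b\ge N(g)\,|a(f)|\,b .
\]

(2) Each conjugate disc contains $N(g)$ roots of $g$, so $\mu\le N_0/c$. Let $\Delta$ be the body of Lemma \ref{okounkov} in the coordinates $(a,N)$, and let $[a_-,a_+]$ be its first projection. Then $-1/(cb)\le a_-\le0<a_+\le1/(cb)$. By the computation for $f_1$, the lattice is $\frac1\iota\Z\times N_0\Z$, and $\Delta$ contains $[a_-,a_+]\times\{0\}$. It also contains a point of height at least $c$. Therefore $(a,N_0)$ is interior to $m\Delta$ whenever
\[
ma_-+\tfrac23\delta<a<ma_+-\tfrac23\delta .
\]
For such $a\in\frac1\iota\Z$, Lemma \ref{okounkov} gives $(a-a_\omega,N_0-N_\omega)\in m\Delta$. In particular $N_\omega\le N_0$.

Take first a large $a$ and the least admissible $m$. Then $a-a_\omega\le ma_+\le a+\delta$. Take next a large $m$ and the least admissible $a$. Then $a_\omega\le a-ma_-\le\delta+1/\iota$.
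\end{proof}

\subsection{Quasi-monomiality}

\begin{thm}\label{qm}
Let $Y$ be a regular projective variety of dimension at most three over an $F$-finite field. Let $D$ be an effective divisor and $\bb_1,\bb_2,\dots$ non-zero ideals on $Y$. Put
\[
\phi(u)=\sup_mu(\bb_m)/m,\qquad\Phi(u)=A_Y(u)+u(D)-\phi(u),
\]
and assume that $\Phi\ge0$ on quasi-monomial valuations. Let $v$ be a non-trivial valuation. Assume that $A_Y(\tv)$ stays bounded and $\Phi(\tv)\to0$, as $\tv$ runs through the retractions of $v$ to higher and higher SNC models. Then $v$ is quasi-monomial.
\end{thm}

\begin{proof}
\textbf{Step 1}: We reduce to a polynomial ring. Let $(R,\m,\kappa)$ be the local ring at the center of $v$ on a high regular model. We may assume that the residue field of $v$ is algebraic over $\kappa$, and that some regular parameters $t_1,\dots,t_d$ have values forming a basis of $\Gamma_v\otimes\Q$. If $\dim R=d$, then $v$ is monomial. Otherwise there is either one more parameter $x$, or $d=1$ and there are two more, $x$ and $y$. We derive a contradiction in both cases.

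Let $S\subseteq\widehat R$ be the polynomial ring in the parameters over a coefficient field $\kappa$. By Izumi's inequality, $v$ and all Abhyankar valuations centered at $\m$ are comparable with $\ord_\m$. So they extend to $\widehat R$ and restrict to $S$ with the same graded ring. The same holds with $R$ and $S$ exchanged. By \eqref{Aformula} this correspondence preserves the log discrepancy, which we denote by $A$. On $S$ we have $A=A_\omega$, where $\omega$ is the product of the differentials of the variables and a form of $\kappa$. Moreover $\Phi(u)=A(u)+u(h)-\phi(u)$ for some $h\in R$.

\textbf{Step 2}: For valuations on $S$, put $\dist(u,u')=\sup_f|u(f)-u'(f)|/\deg f$. There is a constant $C_1$ such that, for all high retractions $\tv$ and all Abhyankar valuations $u$ with $\dist(\tv,u)\le v(\m)/8$,
\begin{equation}\label{slope}
A(u)\ge A(\tv)-\Phi(\tv)-C_1\dist(\tv,u).
\end{equation}
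Indeed, truncating $f$ in degree $4\tv(f)/v(\m)$ shows that
\[
|u(f)-\tv(f)|\le4\dist(\tv,u)\,\tv(f)/v(\m)\qquad(f\in\widehat R).
\]
So \eqref{slope} follows from $\Phi(u)\ge0$.

Let $K_1$ be generated over $\kappa$ by the variables other than $x$. Then $\tv$ is attached to a disc over $\tv|_{K_1}$, of level $\widetilde\rho$ say. Let $\tv^\rho$, for $\rho\le\widetilde\rho$, be attached to the larger concentric discs. Fix a small $\sigma>0$, and take $\tv$ so high that $\Phi(\tv)\le\sigma/2$. By \eqref{slope} and Lemma \ref{disc}(2),
\[
\dist(\tv,\tv^{\widetilde\rho-\sigma})\ge\frac1{2C_1}\int_{\widetilde\rho-\sigma}^{\widetilde\rho}N_0 .
\]
Put $c=1/(3C_1)$. Since $\partial_\rho\tv^\rho(g)=N(g)$, we conclude:
\begin{equation}\label{mass}
N(g)\ge cN_0\deg g>0\quad\text{for some $g\in S$ and some generic $\rho\in(\widetilde\rho-\sigma,\widetilde\rho)$.}
\end{equation}

\textbf{Step 3}: We exclude the case $S=\kappa[t_1,\dots,t_d,x]$. Fix $m>d+2/c$, and choose a $v$-orthogonal basis of the space $S_m$ of polynomials of degree at most $m$. The point $v$ of the Berkovich line over $\kappa(t_1,\dots,t_d)$ is of type 1 or 4. So some disc strictly containing it contains no root of the basis elements. If $\sigma$ is small and $\tv$ is high, this disc also contains all $\tv^\rho$ with $\rho\ge\widetilde\rho-\sigma$. Then $v\le\tv^\rho\le\tv\le v$ on $S_m$, and hence $N=0$ on $S_m$.

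On the other hand, apply Lemma \ref{okounkov} with $K_0=\kappa$ to the valuation $\tv^\rho$ of \eqref{mass}. For $l=1,2$ there is an element of the value group of the form
\[
\gamma=\frac{lN_0}{N(g)}\,\tv^\rho(g)+\sum_ic_i\,v(t_i),\qquad0<c_i\le1 .
\]
Both are interior to $m\Delta$. So $N$ takes two different values on $S_m$, a contradiction.

From now on $S=\kappa[t,x,y]$, $K_0=\kappa(t)$ and $v(t)=1$. Let $\Lambda$ be a large number. All constants below, including those implied by $O(-)$, are independent of $\Lambda$, $\sigma$ and $\tv$.

\textbf{Step 4}: We choose a path in the $y$-line. The valuation $w=v|_{K_0(y)}$ is not Abhyankar. By Izumi's inequality, $w(P)/\deg P$ is bounded for monic $P$ with integral coefficients. By \cite{Mac}, the path from the Gauss point to $w$ is therefore a union of infinitely many edges, on which the key polynomials have degrees $b_1<b_2<\cdots$, with $b_l\mid b_{l+1}$. Let $\ell_l$ be the increase of the value of the key polynomial along the $l$-th edge. The values at both of its ends lie in $b_{l+1}^{-1}\Z$. Thus
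\[
\ell_l\ge1/b_{l+1},\qquad\sum_l\ell_l/b_l=\sup_{P\text{ monic}}w(P)/\deg P<\infty .
\]

There are $0<\sigma<1/\Lambda$ and indices $l<l'$ such that
\[
b_l\ge\Lambda,\qquad b_{l'}\ge\Lambda b_l,\qquad\sum_{i\ge l'}\ell_i>\Lambda\sigma,\qquad\sum_{i>l}\ell_i/b_i<\sigma/\Lambda .
\]
This is clear if $\sum\ell_i=\infty$. Otherwise put $L_l=\sum_{i\ge l}\ell_i$ and $\sigma=L_{l'}/(2\Lambda)$. It is enough to keep $L_{l+1}/L_{l'}$ bounded for arbitrarily large $l$. If $b_{l+1}\ge\Lambda b_l$ infinitely often, take $l'=l+1$. If not, then $L_l$ decays at most exponentially, and $l'=l+\lceil\log_2\Lambda\rceil$ works for infinitely many $l$.

Take $\tv$ high, so that its restriction $w_0$ to $K_0(y)$ is divisorial and close to $w$. Let $w_s$ be the path from $w_0$ towards the Gauss point, parametrized so that the value of the key polynomial decreases at unit speed. Let $b(s)$ be the degree of the key polynomial. We stop at a rational time $s_2$ just after entering the $l$-th edge. Since $w_0\le w$ on integral polynomials, we have
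\begin{equation}\label{path}
b(s_2)\ge\Lambda,\qquad b(s)\ge\Lambda b(s_2)\ \text{ for }s\le\Lambda\sigma,\qquad\int_0^{s_2}\frac{ds}{b(s)}\le\frac\sigma\Lambda .
\end{equation}

\textbf{Step 5}: We lift the path to a rectangle of discs. Take $g$ as in \eqref{mass}, of degree $m$, with roots $\alpha_i$ in $x$. Lift $w_s$ continuously to the splitting field of $g$. Let $\Pi(s,\rho)$ be $m^{-2}$ times the number of pairs $(i,j)$ with $w_s(\alpha_i-\alpha_j)\ge\rho$. It is non-increasing in $\rho$, and it is the $\rho$-derivative of
\[
m^{-2}\sum_{i,j}\min\{w_s(\alpha_i-\alpha_j),\rho\}.
\]
This sum is a Gauss value of $\prod(\eta-\alpha_i+\alpha_j)$. Up to sign, that product is the resultant of $g(x)$ and $g(x+\eta)$, divided by a power of the leading coefficient. Both have degree at most $2m^2$ in $y$. So the $s$-derivative of the displayed function is $O(1/b(s))$.

Fix an integer $J>16/c^2$. Choose an interval of length $\sigma/J$ in $[\widetilde\rho-2\sigma,\widetilde\rho-\sigma]$ on which $\Pi(0,-)$ varies by at most $1/J$. Let $[\rho_0,\rho_2]$ be its middle third and $\rho_1$ its midpoint. By \eqref{path}, the averages of $\Pi(s,-)$ over the outer thirds differ by $O(1/\Lambda)$ from those of $\Pi(0,-)$. Hence $\Pi(s,-)$ varies by less than $c^2/8$ on $[\rho_0,\rho_2]$, for every $s$.

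Call a disc \emph{heavy} if it contains at least $cm/4$ roots. Counting pairs of roots, we find for levels in $[\rho_0,\rho_2]$:
\begin{enumerate}[label=(\alph*)]
\item no disc contains two disjoint heavy discs;
\item a disc with at least $cm/2$ roots contains a heavy disc of level $\rho_2$.
\end{enumerate}

We claim that there is a continuous family $v_{s,\rho}$ of heavy discs of level $\rho$ over $w_s$, for $(s,\rho)\in[0,s_2]\times[\rho_0,\rho_1]$, with $v_{0,\rho}=\tv^\rho$. It will be centered at a fixed root on each of finitely many intervals of $s$. Suppose that it is constructed up to time $s$. Lemma \ref{thin}(1), with $c/4$ in place of $c$, and \eqref{path} give
\begin{equation}\label{slow}
\dist(v_{s,\rho},\tv^\rho)=O(\sigma/\Lambda).
\end{equation}
Thus $v_{s,\rho_1}(g)-v_{s,\rho_0}(g)\ge(\rho_1-\rho_0)cm/2$, and the disc of level $\rho_0$ has at least $cm/2$ roots. By (b) and (a), the disc of level $\rho_1$ contains a heavy disc of level $\rho_2$. We continue the family with a root in this last disc as center. The functions $w_s(\alpha_i-\alpha_j)$ are Lipschitz for $\alpha_i\ne\alpha_j$, so the discs stay heavy for a definite time. This proves the claim.

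\textbf{Step 6}: We find a point where $\mathcal A(s,\rho)=A(v_{s,\rho})$ does not vary with $s$. Call $(s,\rho)$ \emph{general} if $1,s,\rho$ are linearly independent over $\Q$. Take an SNC model on which $t$, $g$ and the finitely many key polynomials $P$ of the path are monomial. At a general point the values of $t,P,g$ are independent, so $v_{s,\rho}$ is monomial at a triple point. By continuity every $v_{s,\rho}$ is monomial, and the weights are rational piecewise linear functions of $(s,\rho)$.

Thus finitely many rational segments cut the rectangle into polygons with the following properties. On each polygon $\mathcal A$ is affine, and the graded rings at its general points are the same. In particular $\beta$ is constant on it. By Lemma \ref{disc}(2) and Lemma \ref{thin}(2),
\[
\partial_\rho\mathcal A=N_\omega=N_0,\qquad\partial_s\mathcal A=-a_\omega\le\frac{48N_0}{c^2b(s)} .
\]
So $\mathcal A$ does not increase along the curves $d\rho/ds=-48/(c^2b(s))$. These curves descend by $O(\sigma/\Lambda)$ in total. Together with \eqref{slope} and \eqref{slow}, this gives
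\begin{equation}\label{pinch}
A(\tv)-O(\sigma)\le\mathcal A\le A(\tv)
\end{equation}
on the lower half of the rectangle.

By (a), the number of conjugates of our disc does not depend on $\rho$. So Lemma \ref{disc}(1) shows that $N_0$ is non-decreasing in $\rho$, and that $G^0$ can change with $\rho$ only when $N_0$ does. By \eqref{pinch}, $N_0=O(1)$ on the lowest quarter of the rectangle. There $\iota\le\mu\le C_2$ for a constant $C_2$. Since $b\ge\Lambda$ and $a_\omega\in\frac1\iota\Z$, Lemma \ref{thin}(2) now says that
\begin{equation}\label{two}
a_\omega\in\{0,1/\iota\}.
\end{equation}

Fix an irrational $\rho$ in the lowest quarter. Along this horizontal line, $\partial_s\mathcal A$ is either $0$ or at most $-1/C_2$. By \eqref{pinch}, it is $0$ at some general point with $s\le\Lambda\sigma$.

\textbf{Step 7}: We show that from this point on, $\partial_s\mathcal A=0$ and $\beta$ is constant. By \eqref{stein} and \eqref{path} this gives $\Lambda b(s_2)\le\beta\le C_2b(s_2)$, which is the desired contradiction.

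The line meets no vertex and no horizontal edge. Suppose that it leaves a polygon with $\partial_s\mathcal A=0$ through an edge which is not vertical. As $N_0$ is non-decreasing in $\rho$, the function $\mathcal A$ is convex across the edge. So $\partial_s\mathcal A\ge0$ on the next polygon, and it vanishes there by \eqref{two}. The two affine functions then coincide. Hence $N_0$, $G^0$ and $\beta$ do not change.

Suppose that the edge is vertical, and let $u=v_{s,\rho}$ be the crossing point. Then $s$ is rational, and the residue field of $u$ is the function field of a regular projective curve $\mathcal C$. We take degrees over its field of constants. A closed point $Q\in\mathcal C$ defines a valuation $o_Q$ on $G^0$, trivial on $\gr K_0$ and equal to $\ord_Q$ in degree zero. Extend it by $o_Q(g/\partial_{N(g)}g)=0$.

The rank two valuation $(u,o_Q)$ is attached to a heavy disc of level $\rho$ over a refinement of $w_s$. Its number $N_0$ is that of $u$, and its number $b$ is at least $b(s_2)$. The two one-sided $s$-derivatives of $v_{s,\rho}$ define distinct points $Q_-$ and $Q_+$. The corresponding valuations have the same invariants as the previous and the next polygon, respectively. So \eqref{two} holds for every $Q$.

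Let $\frac1{m_Q}\Z$ be the value group of $o_Q$, and let $A_Q$ be the second component of $A_\omega(u,o_Q)$. Then
\[
A_Q\in\{0,\pm1/m_Q\},\qquad A_{Q_-}=0,\qquad A_{Q_+}\le0 .
\]
Divide a power $\omega^{\otimes l}$ by a monomial in $t$ and $g/\partial_{N(g)}g$ of value $lA(u)$. Its residue is a pluricanonical form on $\mathcal C$, of order $l(A_Q-1)$ at $Q$. Hence
\[
\sum_Q(A_Q-1)\deg Q=\deg K_{\mathcal C}\ge-2 .
\]
It follows that $\deg Q_\pm=1$, that $A_{Q_+}=0$, and that $m_Q=1$ for all other $Q$. In particular $\partial_s\mathcal A=0$ on the next polygon.

Finally, write $\Gamma_u\cap\Q=\frac1E\Z$ and choose $\pi$ with $u(\pi)=1/E$. Let $f$ be the residue of $\pi^E/t$. Then $o_Q(\pi)=\ord_Q(f)/E$, so
\[
\beta(Q)=[\kappa(Q):\kappa]\cdot\gcd(E,\ord_Qf).
\]
We know that $E$ divides $\ord_Qf$ for $Q\neq Q_\pm$. As $\Div f$ has degree zero, $E$ also divides $\ord_{Q_-}f+\ord_{Q_+}f$. Therefore $\beta(Q_-)=\beta(Q_+)$.
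\end{proof}

\subsection{The lower bound}

\begin{thm}\label{lct}
Theorem \ref{E} holds.
\end{thm}

\begin{proof}
Suppose not. Then there are data $(Y_i,D_i,\ba_i,\ell_i)$ as in the statement, and multiples $v_i$ of divisorial valuations with $A_{Y_i}(v_i)=1$ and $a(v_i)\to0$. Let $Y$ and $D$ be the corresponding objects over the ultraproduct of the ground fields.

Put $\bb_{m,i}=\tau(\ba_i^{m/\ell_i})$. For $e\gg0$, the sheaf $\bb_{m,i}\otimes\omega_{Y_i}(Nm+4)$ is a quotient of a sum of copies of
\[
F^e_*\,\omega_{Y_i}\big(q(Nm+4)-\lceil qm/\ell_i\rceil N\ell_i\big).
\]
This sheaf is $0$-regular by Serre vanishing, hence globally generated (cf.~\cite{Mus}). So for each $m$, the ideals $\bb_{m,i}$ form a bounded sequence and define an ideal $\bb_m$ on $Y$. Let $\Phi$ be as in Theorem \ref{qm}. By \eqref{test} and Subsection \ref{ultra}, $\Phi\ge0$ on quasi-monomial valuations, and $\Phi(\ord_E)\ge\epsilon$ for all prime divisors $E$ over $Y$.

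By Izumi's inequality, $v(f)=\lim v_i(f_i)$ defines a valuation on the function field of $Y$. By \eqref{test},
\[
v(\bb_m)/m\ge1+v(D)-1/m .
\]
In particular $v$ is non-trivial. The weights of a retraction $\tv$ are the limits of the weights of the corresponding retractions of the $v_i$. So $A_Y(\tv)\le1$, and $\Phi(\tv)\to0$. By Theorem \ref{qm}, $v$ is quasi-monomial, and $\Phi(v)=0$.

For every $\eta>0$, Dirichlet's theorem gives a positive integer multiple $lv$ whose weights are within $\eta$ of positive integers. Let $u$ be the monomial valuation with these integer weights. Then $u\ge(l-O(\eta))v$ on the local ring, and $A_Y(u)+u(D)$ is linear in the weights. So $\Phi(u)=O(\eta)$. But $u$ is a positive integer multiple of some $\ord_E$, so $\Phi(u)\ge\epsilon$. This is a contradiction.
\end{proof}

\section{Boundedness}

In this section, we prove Theorems \ref{A} and \ref{B}.

\begin{prop}\label{main}
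Apply Theorem \ref{fibration} to a sequence of $\epsilon$-lc weak Fano $n$-folds, and assume that $r\le3$. Then $d=0$ and $m$ is bounded. Moreover, there is $\alpha>0$ such that $(X,\alpha B)$ is lc for all $0\le B\sim_\Q L$.
\end{prop}

\begin{proof}
\textbf{Step 1}: We bound thresholds along horizontal divisors. This step is empty if $r=0$. Write $G=\Div g+jL$. Then $g$ is regular on $X^\circ$. By Lemma \ref{chart}(3) and Theorem \ref{fibration}(ii), its zero set on $\Spec\K[W]$ has bounded degree. So there is a bounded sequence of log resolutions $(Y,\Sigma)\to\overline F$ such that $\Sigma$ contains the exceptional locus, this zero set and the hyperplane at infinity.

The complement $Y\setminus\Sigma$ is a localization of $X^\circ$. Thus $K_Y=\Div_Y\omega$ is supported on $\Sigma$. Its coefficients are bounded, because the $y_i$ are coordinates of $\overline F$.

For a $\Q$-Cartier divisor $B$ on $X$, write $B_Y=\sum_{E\subset Y}(\ord_EB)E$. By Theorem \ref{fibration}(ii), $(H\cdot\sO_Y(1)^{r-1})_\K\le C$. So $B_Y$ has bounded degree whenever $0\le B\sim_\Q H$. As $B$ is nef, the negativity lemma and Izumi's inequality give
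\begin{equation}\label{izumi}
\ord_EB\le\ord_EB_Y\le CA_Y(E)
\end{equation}
for all horizontal $E$.

The divisor $L_Y$ is supported on $\Sigma$, and $L\le(n+1)D_0$. So there is a fixed integer $c$ with $L_Y\le c\Sigma$ and $D:=K_Y+c\Sigma\ge0$. Let $\ba$ be the ideal such that $H^0(X,\ell L)$ generates $\ba\cdot\sO_Y(c\ell\Sigma)$. Then
\[
A_Y(E)+\ord_ED-\tfrac1\ell\ord_E\ba=A_X(E)-\tfrac1\ell\ord_E|\ell L| .
\]
Choose $E_0\ge0$ such that $L-\eta E_0$ is ample for small $\eta>0$. Computing on a log resolution of $F$, we find $\eta$ with $\eta\ord_EE_0\le A_X(E)/2$ for all horizontal $E$. For sufficiently divisible $\ell$, the right-hand side above is then at least $\epsilon/2$. Here $\eta$ and $\ell$ may depend on the index. Theorem \ref{E} and \eqref{izumi} yield
\begin{equation}\label{threshold}
\ord_EB\le CA_X(E)\qquad(E\text{ horizontal},\ 0\le B\sim_\Q H).
\end{equation}
The same inequality holds for $G$, with another constant.

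\textbf{Step 2}: We show that $m$ is bounded if $r\ge1$. Suppose that $m\to\infty$. Let $E$ be a prime divisor on $F$, and let $\iota$ be the denominator of $\ord_EL$. Proposition \ref{index}, Theorem \ref{fibration}(iii) and \eqref{threshold} give
\[
\epsilon\le A_X(E)\le(1+o(1))/\iota ,
\]
uniformly in $E$. If $d=0$, then $F=X$ and this is trivial. Hence $IL$ has integer coefficients on $F$, for a fixed integer $I>0$.

The coefficients of $K_Y+L_Y$ are at least $\epsilon-1$. By \eqref{izumi} for $B=D_0$, we have $\ord_EL_Y-\ord_EL\le CA_Y(E)/m$. Thus every prime divisor $E$ on $F$ satisfies
\[
A_Y(E)-(1-\epsilon)\ord_E\Sigma\le(1+o(1))A_X(E)<1+\epsilon .
\]
If $E$ is exceptional over $Y$, this forces it to be one of finitely many toroidal divisors of $(Y,\Sigma)$. After replacing $Y$ by a bounded higher model, we may assume that every prime divisor of $F$ appears on $Y$.

For $0\le l\le m$, put $P_l=\lfloor lIL_Y\rfloor$. We have $mL_Y\sim(D_0)_Y$, and this divisor is effective of bounded degree. So the integers
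\[
P_l\cdot\sO_Y(1)^{r-1}\qquad\text{and}\qquad P_l\cdot\Sigma'\cdot\sO_Y(1)^{r-2}
\]
are bounded, where $\Sigma'$ runs through the components of $\Sigma$. The second kind is omitted if $r=1$. As $m\to\infty$, they all agree for some $l\ne l'$. Since $P_l-P_{l'}$ is supported on $\Sigma$, it is numerically trivial by the Hodge index theorem.

On a common model of $Y$ and $F$, its pullback differs from that of $(l-l')IL$ by a divisor which is exceptional over $F$. Intersecting with $L^{r-1}$, we get $(L^r)_\K=0$. This is impossible, because $L$ is nef and big.

\textbf{Step 3}: We show that $m$ is bounded if $r=0$. Now $Z$ is birational to $X$. Put $l=\lceil m/2\rceil$, and fix $\theta>0$ with $\theta j\le l$. For $q\gg0$ and $a=\lfloor\theta q\rfloor$, there is a non-zero form $\xi$ with poles at most $q(l+1)L-aG$. Since $\lambda(M)\to\infty$, the space $H^0(aM)\xi$ separates $(n+2)q$-jets at a general point. Its image under $T^e$ lies in $H^0(lL)\omega$ and separates $1$-jets there. The minimality of $m$ gives $m\le l$, so $m=1$.

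\textbf{Step 4}: Now $j$ is bounded. Suppose that $d\ge1$. By \eqref{threshold}, Theorem \ref{base} applies with a fixed $\theta>0$. So $\lambda(M)$ is bounded, which contradicts Theorem \ref{fibration}(iii). Thus $d=0$. Every divisor over $X$ is then horizontal, and the last assertion follows from \eqref{threshold}.
\end{proof}

\begin{thm}\label{final}
Theorems \ref{A} and \ref{B} hold.
\end{thm}

\begin{proof}
Take any sequence of $\epsilon$-lc weak Fano $n$-folds with $n\le4$, and apply Theorem \ref{fibration}. If $d\ge1$, then $r\le3$, which contradicts Proposition \ref{main}. So $d=0$ and $\K=k$. By Theorem \ref{fibration}(ii) and (iv), we have $L^n\le H^n\le C$, and the birational models $\overline F$ of $X$ form a bounded sequence.

Thus neither the volume nor the least degree of a projective birational model can tend to infinity along a sequence in $\mathcal D$. Varieties of bounded dimension and degree form a bounded family (cf.~\cite[Section 2.7]{Sat}). This proves Theorem \ref{A}.

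If $n\le3$, then Proposition \ref{main} always applies. So $m$ is bounded on this part of $\mathcal D$, and the thresholds are bounded from below. By Lemma \ref{chart}(1), the system $|D_0+2D_1|=|((2n+3)m-2)L|$ is birational. Taking a common multiple of the finitely many coefficients which occur, we obtain Theorem \ref{B}.
\end{proof}

\end{document}
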